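# Minimax rates for panel regression with interactive fixed effects: arbitrary designs and a growing number of factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate $\beta$ in the $n\times T$ model $Y=\beta X+M+E$, where $M$ is an arbitrary matrix of rank at most $r$. Zhu (2019) obtained the rate $(nT)^{-1/2}$ without strong factors, assuming i.i.d. Gaussian errors and a Gaussian factor model for $X$. For general regressors and heteroskedastic errors, the benchmark rate is $1/\min(n,T)$. We show that for fixed $r$ and every design $X$, the minimax error is of order $\sigma/\operatorname{dist}_F(X,\{\operatorname{rank}\le 2r\})$, where $\sigma$ is the noise level. The errors need only two moments and may be heteroskedastic and correlated. This gives the rate $(nT)^{-1/2}$ for all ratios of $n$ to $T$ under the usual non-collinearity condition. For regular designs we also find the sharp dependence on $r$. The minimax error is of order $\sigma r/\sqrt{nT}$ when the error covariance is unknown, and $\sigma r/(\log(er)\sqrt{nT})$ for Gaussian white noise of known variance.

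## 1. Introduction

### 1.1 The model

We observe $n\times T$ matrices $X$ and
$$Y=\beta X+M+E,\qquad \beta\in\mathbb R,\qquad \operatorname{rank}M\le r,$$
where $r\ge1$ is a known upper bound. The factors in $M$ may be strong, weak or absent. We condition on $X$ and $M$, so they may depend on each other in any way.

Put $m=\min(n,T)$. Let $s_1\ge s_2\ge\cdots$ be the singular values of $X$, and let
$$d_j=d_j(X)=\Big(\sum_{i>j}s_i^2\Big)^{1/2}$$
be the Frobenius distance from $X$ to the matrices of rank at most $j$. For matrices, $\|\cdot\|$ is the operator norm and $\operatorname{sym}A=(A+A^\top)/2$. The letter $G$ denotes a matrix of i.i.d. $N(0,1)$ entries, and $\varphi$ its density.

Write $E\in\mathcal E(\sigma)$ if $E=PW$, where $P$ is deterministic with $\|P\|\le1$, and $W$ has independent centered rows with covariance matrices $\preceq\sigma^2I$. Neither $P$ nor the laws of the rows are known. This allows heavy tails, heteroskedasticity, unit-specific serial correlation and cross-sectional mixing. For deterministic $A,B$ we have $AEB\in\mathcal E(\|A\|\|B\|\sigma)$.

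Fix $\alpha\in(0,1/2)$. The minimax error $\mathcal R$ is the infimum of all $x$ for which some, possibly randomized, estimator satisfies
$$\sup_{\beta,\ \operatorname{rank}M\le r,\ E\in\mathcal E(\sigma)}\mathbb P(|\hat\beta-\beta|>x)\le\alpha .$$
Let $\mathcal R_0\le\mathcal R$ be the same quantity when $E=\sigma G$. Constants $C$ are absolute, constants in $\lesssim$ depend only on $\alpha$, and $1/0=\infty$.

### 1.2 Previous results

With strong factors, Bai (2009) obtained the rate $(nT)^{-1/2}$. Without conditions on factor strength, the best results I know of are the following. All concern fixed $r$.

- Zhu (2019, Theorem 6) attains $(nT)^{-1/2}$. It is assumed that $X=D+u$ with $D$ of bounded rank, that $u$ and $E$ are independent matrices of i.i.d. Gaussians, that $M$ does not depend on $u$, and that $\beta$ is bounded. Theorem 7 there shows that robust confidence intervals cannot match the efficiency available under strong factors.
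- Moon and Weidner (2015) prove the rate $m^{-1/2}$ for least squares with general regressors.
- Armstrong, Weidner and Zeleneev (2022, revised 2024), henceforth AWZ, improve this to $1/m$, allowing heteroskedastic and weakly dependent errors. This is the parametric rate only if $n\asymp T$. Freeman (2026, Example 1) notes that otherwise their intervals have no power against alternatives at distance $(nT)^{-1/2}$.
- Higgins (2021, Proposition 1) obtains $\sqrt{T/n}$, which is parametric for bounded $T$.

### 1.3 New results

**Theorem 1 (upper bound).** Let $0\le l<r$ be an integer, let $\kappa=\sqrt{r/(l+1)}$, and suppose $d_{2r+2l}>0$. There is an estimator, depending only on $(Y,X,r,l)$, such that
$$\mathbb P\Big(|\hat\beta-\beta|>Ct\,\frac{\sigma\kappa r}{d_{2r+2l}}\Big)\le t^{-2}$$
for all $t,\sigma>0$, all $\beta$, all $M$ of rank at most $r$ and all $E\in\mathcal E(\sigma)$. Taking $l=0$ or $l=\lfloor r/2\rfloor$ gives
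$$\mathcal R\lesssim\sigma\min\{r^{3/2}/d_{2r},\ r/d_{3r}\}.$$

**Theorem 2 (lower bound).** (a) For every $X$ and $r$,
$$\mathcal R_0\gtrsim\frac{\sigma}{d_{2r}},\qquad \mathcal R\gtrsim\sigma\max_{0\le j\le2r}\frac{2r+1-j}{d_j}.$$
The second bound holds even in the submodel where the rows of $E$ are i.i.d. $N(0,\Sigma)$, with $\Sigma$ unknown and $\frac12\sigma^2I\preceq\Sigma\preceq\sigma^2I$.

(b) Suppose a confidence interval has coverage at least $1-\alpha$ throughout that submodel. At every $(\beta,M)$ with $\operatorname{rank}M=r_*\le r$ and $E=\sigma G$, its expected length is
$$\gtrsim\sigma\max_{0\le j\le r-r_*}\frac{r-r_*+1-j}{d_j}.$$

**Theorem 3 (white noise).** If $r\le m/100$, then
$$\frac{\sigma r}{\log(er)\sqrt m\,s_{r+1}}\ \lesssim\ \mathcal R_0\ \lesssim\ \frac{\sigma r}{\log(er)\sqrt m\,s_{\lceil m/2\rceil}}.$$

Together these give three sharp statements.

1. **Every design, fixed $r$.** Both $\mathcal R$ and $\mathcal R_0$ are of order $\sigma/d_{2r}(X)$, with constants depending only on $r$ and $\alpha$. Under the non-collinearity condition $d_{2r}^2\gtrsim nT$, the rate $(nT)^{-1/2}$ holds for every shape of panel. Given a bound on $\sigma$, there are finite-sample confidence intervals with length of this order.

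2. **Every $r$.** Whenever $d_{3r}\asymp d_r$, we have $\mathcal R\asymp\sigma r/d_r$.

3. **The cost of an unknown covariance.** Call $X$ *regular* if $r\le m/100$ and $s_{r+1}\asymp s_{\lceil m/2\rceil}\asymp\sqrt{\max(n,T)}$. Then
$$\mathcal R\asymp\frac{\sigma r}{\sqrt{nT}},\qquad \mathcal R_0\asymp\frac{\sigma r}{\log(er)\sqrt{nT}}.$$

The gain can be polynomial even when $n=T$. The staggered adoption design $X_{it}=\mathbf 1\{t\ge i\}$ has $s_j=1/\big(2\sin\frac{(2j-1)\pi}{4n+2}\big)\asymp n/j$. Hence $\mathcal R\asymp\sigma r^{3/2}/n$ for $r\le n/6$. The bias bound in the AWZ construction is at least of order $\|E\|/\sum_js_j$, which here is $\sigma/(\sqrt n\log n)$ under white noise.

The next corollary strengthens Zhu's Theorem 6.

**Corollary 4.** Let $X=D+\sigma_uG$, where $D$ is deterministic and of any rank. Suppose that $E\in\mathcal E(\sigma)$ conditionally on $(X,M)$, that $m\ge4r$, and that $\max(n,T)\ge16$. The estimator of Theorem 1 with $l=\lfloor r/2\rfloor$ satisfies
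$$\mathbb P\Big(|\hat\beta-\beta|>Ct\frac{\sigma r}{\sigma_u\sqrt{nT}}\Big)\le t^{-2}.$$
If $\operatorname{rank}D\le r\le m/100$, then $X/\sigma_u$ is regular with probability at least $1-2e^{-\max(n,T)/200}$.

The upper bound extends to several regressors.

**Theorem 5.** Let $X_1,\dots,X_\nu$ be linearly independent, $X(b)=\sum_ib_iX_i$ and $Y=X(\beta)+M+E$. With $l,\kappa$ as in Theorem 1, suppose that $d_{2r+2l}(X(b))\ge\gamma\|X(b)\|_F$ for some $\gamma>0$ and all $b$. There is an estimator, not depending on $\sigma$, such that
$$\mathbb P\big(\|X(\hat\beta-\beta)\|_F>C_{\nu,\gamma,\kappa}\,t\sigma r\big)\le t^{-2}$$
for all $t>0$, all $\beta$, all $M$ of rank at most $r$ and all $E\in\mathcal E(\sigma)$.

**Scope.** The constants are not optimized for practical use. The exact dependence on $r$ remains open when $d_{3r}\ll d_r$. The lower bounds are conditional on $X$, so the nuisance parameters may depend on $X$, as in AWZ. The high-level error conditions of AWZ and the class $\mathcal E(\sigma)$ are not nested.

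### 1.4 Methods and standard tools

The estimator uses a regularized log-determinant. Determinants are affine in each row, which makes them insensitive to the unknown error covariance. They are polynomials of degree at most $r$ along a direction of rank $r$, which limits the effect of $M$ whatever its size.

Several ingredients come from elsewhere. The second-moment expansion in minors follows Bordenave, Chafaï and García-Zelada (2022). Projection onto the span of the regressors is used by Higgins (2021), and tournaments of tests by Birgé (1983). Theorem 3 uses polynomial approximation and moment matching, as in Lepski, Nemirovski and Spokoiny (1999), Cai and Low (2011) and, for matrices, Thépaut and Verzelen (2021). The principle behind Lemma 10 also underlies the locally stationary distributions of Liu et al. (2024).

We use the Cauchy–Binet formula, the Weyl and Courant–Fischer theorems, and Mirsky's inequality $\sum_i(s_i(A)-s_i(B))^2\le\|A-B\|_F^2$. We also use three probabilistic facts.

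- **(P)** A Gaussian law with covariance $\preceq I$ satisfies $\operatorname{Var}f\le\mathbb E|\nabla f|^2$ for locally Lipschitz $f\in L^2$.
- **(DS)** If $G$ is $k\times k'$ with $k\le k'$, each of the bounds $s_1(G)\le\sqrt{k'}+\sqrt k+t$ and $s_k(G)\ge\sqrt{k'}-\sqrt k-t$ fails with probability at most $e^{-t^2/2}$ (Davidson and Szarek, 2001).
- **(BL)** Under a density proportional to $e^{-V}$ on a convex body, with $\nabla^2V\succeq I/2$, unit linear functionals have variance at most $2$ (Brascamp and Lieb, 1976). Applying this to exponential tilts shows that they are sub-Gaussian about their means, with variance proxy $2$.

## 2. Determinants under noise

For matrices $A,Z$ of the same shape, Cauchy–Binet gives
$$\det(I+wA^\top Z)=\sum_{i\ge0}w^ig_i(Z),\qquad g_i(Z)=\sum_{|I|=|J|=i}\det A_{IJ}\det Z_{IJ}.$$
Distinct minors of $G$ are orthogonal in $L^2$, and a minor of order $i$ has second moment $i!$. Also, $\sum_{I,J}(\det A_{IJ})^2$ is the $i$th elementary symmetric function of the squared singular values of $A$. Therefore
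$$\mathbb E g_i(G)^2\le\|A\|_F^{2i}.\tag{1}$$

**Lemma 6.** Let $f$ be a vector-valued linear combination of minors, including the empty minor $1$. If $E\in\mathcal E(\sigma)$, then $\mathbb Ef(E)=f(0)$ and $\mathbb E|f(E)|^2\le\mathbb E|f(\sigma G)|^2$.

*Proof.* By Cauchy–Binet, $f(PW)$ is affine in each row of $W$. This gives the mean. For a centered vector $w$,
$$\mathbb E|a+Bw|^2=|a|^2+\operatorname{tr}(B\operatorname{Cov}(w)B^\top).$$
So replacing the rows of $W$ one at a time by independent $N(0,\sigma^2I)$ rows cannot decrease the second moment. The resulting matrix $\sigma PG$ has independent centered columns with covariance $\preceq\sigma^2I$. Repeat the argument with columns. ∎

For a square matrix $K$, put $R_K=(rI+K^\top K)^{-1}$ and
$$h(K)=\tfrac12\log\det(rI+K^\top K),\qquad a(K)=\operatorname{tr}R_K.$$
The gradient $\nabla h(K)=KR_K$ has singular values $s_i(K)/(r+s_i(K)^2)$. Hence
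$$\|\nabla h(K)\|\le\frac1{2\sqrt r},\qquad \|\nabla h(K)\|_F^2\le a(K).\tag{2}$$

**Lemma 7.** If $a(K)\le9$ and $E\in\mathcal E(\sigma)$, then $\mathbb P(|h(K+E)-h(K)|>r)\le C\sigma^2$.

*Proof.* We may assume $\sigma^2\le1/200$. Let $K$ be $k\times k$ and write $a=a(K)$. Let $\xi(H)$ be the vector with coordinates
$$e^{-h(K)}r^{(k-|I|)/2}\det(K+H)_{IJ},\qquad |I|=|J|.$$
Each coordinate is a linear combination of minors of $H$. By Cauchy–Binet,
$$|\xi(H)|=e^{h(K+H)-h(K)},\qquad \langle\xi(0),\xi(H)\rangle=\det(I+\nabla h(K)^\top H).$$

*Lower tail.* By Lemma 6, (1) and (2), $\langle\xi(0),\xi(E)\rangle$ has mean $1$ and variance at most $\sum_{i\ge1}(a\sigma^2)^i\le18\sigma^2$. If $|\xi(E)|<e^{-r}$, this inner product is below $1/2$. That has probability at most $72\sigma^2$.

*Upper tail.* Write $g(\lambda)=\det(\lambda I+K^\top K)=\sum_ic_i\lambda^i$, where $c_i$ is the sum of the squared minors of $K$ of order $k-i$. Expand each minor of $K+\sigma G$ in minors of $G$ and use orthogonality. A square submatrix of order $k-i$ lies in $\binom ij^2$ square submatrices of order $k-i+j$, so
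$$\mathbb Ee^{2h(K+\sigma G)}=\sum_ic_i\sum_{j\le i}\binom ij^2j!\,\sigma^{2j}r^{i-j}=\mathbb E\,g\big(|\sqrt r+\sigma\zeta|^2\big).$$
Here $\zeta$ is a standard complex Gaussian, with $\mathbb E|\zeta|^{2j}=j!$. (This is a Gaussian instance of the finite free convolution formulas of Marcus, Spielman and Srivastava, 2022.)

Concavity of $\log g$ gives $g(\lambda)\le g(r)e^{a(\lambda-r)}$ for $\lambda\ge0$. By Lemma 6 and a Gaussian integral,
$$\mathbb E|\xi(E)|^2\le\frac1{1-a\sigma^2}\exp\Big(\frac{a^2\sigma^2r}{1-a\sigma^2}\Big)\le e^{200\sigma^2r}\le1+200\sigma^2(e^r-1).$$
Since $\mathbb E\xi(E)=\xi(0)$ is a unit vector, Chebyshev's inequality gives $\mathbb P(|\xi(E)|>e^r)\le200\sigma^2/(e^r-1)$. ∎

## 3. Upper bounds

Throughout this section, $\Lambda=256$, $q=2r+2l$ and $d=d_q(X)>0$.

### 3.1 A local estimator

**Proposition 8.** There is a continuous function $\phi$, depending only on $(X,r,l)$, with $\phi(0)=0$ and the following property. Let $|u|\le1$, $\operatorname{rank}M\le r$ and $E\in\mathcal E(\sigma)$. Let $\Delta$ be deterministic with $\|\Delta\|_F\le d/(16\Lambda\kappa)$. Then
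$$\mathbb P\big(|\phi(uX+M+\Delta+E)-u|>1/8\big)\le C(\sigma\kappa r/d)^2.$$

*Proof.* Write $Y=uX+M+\Delta+E$.

**Case 1: $s_{q+1}\ge d/(\Lambda\sqrt r)$.** Let $U,V$ contain the leading $k=q+1$ left and right singular vectors of $X$. Then
$$\tilde Y:=\operatorname{diag}(s_1,\dots,s_k)^{-1}U^\top YV=uI+\tilde M+H,$$
where $\operatorname{rank}\tilde M\le r$ and $H$ is the image of $\Delta+E$. Let $\phi(Y)$ be the middle eigenvalue of $\operatorname{sym}\tilde Y$.

At most $l$ eigenvalues of $\operatorname{sym}H$ exceed $\rho=\|H\|_F/\sqrt{l+1}$ in absolute value. Intersect the span of the other eigenvectors with $\ker\tilde M$. This subspace has dimension at least $r+l+1=(k+1)/2$, and on it the Rayleigh quotient of $\operatorname{sym}\tilde Y$ lies in $[u-\rho,u+\rho]$. By Courant–Fischer,
$$|\phi(Y)-u|\le\rho\le\frac1{16}+\frac{\Lambda\kappa}{d}\|U^\top EV\|_F.$$
Since $\mathbb E\|U^\top EV\|_F^2\le k^2\sigma^2\le16r^2\sigma^2$, Markov's inequality finishes this case.

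**Case 2: $s_{q+1}<d/(\Lambda\sqrt r)$.** Let $U,V$ contain the singular vectors with indices $q+1,\dots,\operatorname{rank}X$. Then $S=U^\top XV/d=\operatorname{diag}(x_i)$ satisfies
$$\sum_ix_i^2=1,\qquad 0<x_i<\frac1{\Lambda\sqrt r}.$$
For any $n\times T$ matrix $A$, write $\tilde A=(\Lambda r/d)U^\top AV$. Thus $\tilde X=\Lambda rS$. Define
$$\psi(N)=h(S^{-1}+N)-h(S^{-1}-N),\qquad \phi(Y)=\operatorname*{median}_{t\in[1,2]}\ \frac{\psi(t\tilde Y)}{2t\Lambda r}.$$
We use the lower median under Lebesgue measure. It is 1-Lipschitz in the supremum norm, so $\phi$ is continuous. Clearly $\phi(0)=0$.

*Step 1: the signal.* Let $\operatorname{rank}L\le r$ and $|v|\le2\Lambda r$. Put $K=S^{-1}+vS=\operatorname{diag}(y_i/x_i)$, where $y_i=1+vx_i^2$. Since $|y_i-1|\le2/\Lambda$ and $rx_i^2\le\Lambda^{-2}$,
$$\langle\nabla h(K),S\rangle=\sum_ix_i^2\frac{y_i}{y_i^2+rx_i^2}\in[1-3/\Lambda,\ 1+3/\Lambda].$$
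By the resolvent identity, $R_{K+L}-R_K$ has rank at most $2r$. Hence $\nabla h(K+L)-\nabla h(K)$ has rank at most $3r$. By (2), its operator norm is at most $r^{-1/2}$. Its inner product with $S$ is therefore at most $3\sqrt r\|S\|\le3/\Lambda$ in absolute value. Integrating in $v$,
$$|h(S^{-1}+vS+L)-h(S^{-1}+L)-v|\le6|v|/\Lambda\le12r.\tag{3}$$

*Step 2: the perturbation and the noise.* Weyl's inequality $s_i(K+L)\ge s_{i+r}(K)$ gives
$$a(K+L)\le1+\sum_ix_i^2/y_i^2\le4.$$
The function $s\mapsto(r+s^2)^{-1/2}$ is $(1/r)$-Lipschitz. By Mirsky's inequality, so is $\sqrt{a(\cdot)}$ in the Frobenius norm. Thus $a\le9$ on the Frobenius ball of radius $r$ about $K+L$. By (2), $h$ is 3-Lipschitz on that ball.

Fix $t\in[1,2]$, and take $v=\pm t\Lambda ru$ and $L=\pm t\tilde M$. We have $\|t\tilde\Delta\|_F\le r$, so adding $\pm t\tilde\Delta$ changes $h$ by at most $3r$. Also $\pm t\tilde E\in\mathcal E(2\Lambda r\sigma/d)$. Applying (3) and Lemma 7 for both signs,
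$$\mathbb P\big(|\psi(t\tilde Y)-2t\Lambda ru-\psi(t\tilde M)|>32r\big)\le C(\sigma r/d)^2.\tag{4}$$

*Step 3: the fixed effects.* Every minor of $S^{-1}+t\tilde M$ has degree at most $r$ in $t$. So $e^{2h(S^{-1}+t\tilde M)}$ is a polynomial of degree at most $2r$, positive on $\mathbb R$. If $z_j$ are its complex roots, then
$$\psi(t\tilde M)=\frac12\sum_j\log\frac{|t-z_j|}{|t+z_j|}.$$
Each logarithm has $L^1[1,2]$ norm at most $8$. Indeed, if $|z_j|\ge4$, it is bounded by $\log3$. Otherwise, $\int_1^2\big|\log|t\pm z_j|\big|\,dt\le\log6+2$. Hence
$$\int_1^2|\psi(t\tilde M)|\,dt\le8r,$$
however large $M$ is. So $|\psi(t\tilde M)|\le32r$ outside a set of measure at most $1/4$.

*Step 4: conclusion.* By Fubini and Markov, the set of $t$ for which the event in (4) occurs has measure less than $1/4$, except with probability $C(\sigma r/d)^2$. Then $|\psi(t\tilde Y)-2t\Lambda ru|\le64r$ on more than half of $[1,2]$. This gives $|\phi(Y)-u|\le32/\Lambda=1/8$. Since $\kappa\ge1$, the proof is complete. ∎

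### 3.2 From local to global

The next lemma removes the need to know $\sigma$ or a bound on $\beta$. The model is $Y=X(\beta)+M+E$, with $X(\cdot)$ linear on a Euclidean space with norm $|\cdot|$.

**Lemma 9.** Let $\mathcal L$ be a lattice with at most $n_0$ points in any closed unit ball. Let $\chi$ be a Borel map from matrices to $\{w\in\mathcal L:|w|\le2\}$ that vanishes near the zero matrix. Suppose that
$$\mathbb P\big(|\chi(X(v)+M+E)-v|>1/2\big)\le A^2\sigma^2$$
for all $|v|\le1$, $\operatorname{rank}M\le r$, $\sigma>0$ and $E\in\mathcal E(\sigma)$. Then an estimator built from $\chi$ and $X$ satisfies $\mathbb P(|\hat\beta-\beta|>x)\le34n_0A^2\sigma^2/x^2$ for all $\beta$ and $x>0$.

*Proof.* For $k\in\mathbb Z$ define
$$b_{k-1}=b_k+2^k\chi\big(2^{-k}(Y-X(b_k))\big),$$
with $b_k=0$ for all large $k$. This is consistent because $\chi(2^{-k}Y)=0$ for large $k$. We have $b_k\in2^k\mathcal L$. The limit $\hat\beta=\lim_{k\to-\infty}b_k$ exists and satisfies $|\hat\beta-b_j|\le4\cdot2^j$ for every $j$.

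Call $k$ *bad* if some $b\in2^k\mathcal L$ with $|b-\beta|\le2^k$ has
$$\big|\chi(2^{-k}(Y-X(b)))-2^{-k}(\beta-b)\big|>1/2.$$
There are at most $n_0$ candidates $b$, all deterministic. So $k$ is bad with probability at most $n_0A^2\sigma^24^{-k}$.

If no $k>j$ is bad, downward induction gives $|b_j-\beta|\le2^j$. Thus
$$\mathbb P(|\hat\beta-\beta|>5\cdot2^j)\le n_0A^2\sigma^24^{-j}/3.$$
Choose $j$ with $5\cdot2^j\le x<10\cdot2^j$. ∎

**Proof of Theorem 1.** Take $\mathcal L=\frac14\mathbb Z$, and let $\chi$ be a nearest point to $\phi$ in $\mathcal L\cap[-2,2]$. By Proposition 8 with $\Delta=0$, Lemma 9 applies with $A=C\kappa r/d$. ∎

**Proof of Theorem 5.** Use the norm $|b|=\|X(b)\|_F$. Put $\eta=\gamma/(128\Lambda\kappa)$ and, in orthonormal coordinates, $\mathcal L=\eta\nu^{-1/2}\mathbb Z^\nu$. The candidates are the lattice points of norm at most $2$.

For each pair of candidates $w,w'$ with $|w-w'|>1/8$, taken in a fixed order, let $\phi_{w,w'}$ be the function of Proposition 8 for the design $X(w'-w)$. This design has $d_q\ge\gamma/8$. Declare $w$ the winner if $\phi_{w,w'}(Y-X(w))\le1/2$, and $w'$ otherwise. Let $\chi(Y)$ be the first undefeated candidate in a list beginning with $0$. If there is none, put $\chi(Y)=0$.

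Given $|v|\le1$, choose a candidate $w^*$ with $|w^*-v|\le\eta$. Proposition 8 applies to each match involving $w^*$, with $u\in\{0,1\}$ and $\Delta=X(v-w^*)$. So $w^*$ is undefeated except with probability $C_{\nu,\gamma,\kappa}\sigma^2r^2$. In that case every undefeated candidate is within $1/8+\eta\le1/2$ of $v$.

Taking $v=w^*=0$ and $M=E=0$ shows that at $Y=0$ the candidate $0$ wins each of its matches with margin at least $3/8$. By continuity, $\chi$ vanishes near $0$. Apply Lemma 9. ∎

**Proof of Corollary 4.** By Theorem 1 applied conditionally, it suffices to show $\mathbb Ed_q^{-2}\le C/(\sigma_u^2nT)$, where $q\le3r\le3m/4$. For this we may assume $n\le T$ and $\sigma_u=1$.

Let $X_0$ consist of the first $k=\lceil(n+q)/2\rceil$ rows of $X$. By Cauchy–Schwarz,
$$d_q(X)^2\ge\sum_{q<i\le k}s_i(X_0)^2\ge\frac{(k-q)^2}{\operatorname{tr}(X_0X_0^\top)^{-1}}.$$
Each diagonal entry of $(X_0X_0^\top)^{-1}$ is the inverse squared distance from one row to the span of the others. Given the other rows, this squared distance is noncentral $\chi^2_{T-k+1}$, so its inverse has mean at most $1/(T-k-1)$. We have $k-q\ge n/8$ and $T-k-1\ge\lfloor(T-q)/2\rfloor-1\ge T/20$. Hence $\mathbb Ed_q^{-2}\le1280/(nT)$.

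If $\operatorname{rank}D\le r$, then $s_{r+1}(X)\le\|G\|$ and $s_{\lceil m/2\rceil}(X)\ge s_{\lceil m/2\rceil+r}(G)$. Regularity follows from (DS) with $t=\sqrt T/10$, applied to $G$ and to its first $\lceil m/2\rceil+r\le0.52m$ rows. ∎

## 4. Lower bounds

We need to approximate a given law by a mixture of Gaussians. The following lemma reduces this to a gradient calculation on a set of high probability.

**Lemma 10.** Let $\omega(Y,F)=\pi(F)Q_F(Y)$ be jointly measurable. Here $\pi\ge0$ need not be integrable, and each $Q_F$ is a Gaussian density with covariance $\preceq I$. Let $p$ be a probability density, $0<\eta\le1/12$, and $\mathcal G$ a set with $p(\mathcal G)\ge1-\eta^2$. Suppose that on the open Frobenius $(1/\eta)$-neighborhood of $\mathcal G$, the function
$$\ell(Y)=p(Y)\Big/\int\omega(Y,F)\,dF$$
is positive, finite and $C^1$, with $\|\nabla\log\ell\|_F\le\eta$. Then $p$ is within total variation distance $6\eta$ of a probability mixture of the $Q_F$.

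*Proof.* Put $\chi=(1-2\eta\operatorname{dist}(\cdot,\mathcal G))_+$ and $f=\chi\sqrt\ell$, extended by zero outside the neighborhood. Then $f$ is locally Lipschitz, and $\|\nabla f\|_F\le\frac52\eta\sqrt\ell$ almost everywhere on the neighborhood. Hence
$$\iint f^2\omega=\int\chi^2p\le1,\qquad \iint\|\nabla f\|_F^2\,\omega\le(5\eta/2)^2.$$

Let $\mu(F)=\int fQ_F$. Applying (P) for each $F$ gives $\|f-\mu\|_{L^2(\omega)}\le5\eta/2$. Jensen's inequality gives $\|\mu\|_{L^2(\omega)}\le1$. So $\iint|f^2-\mu^2|\,\omega\le5\eta$.

The $Y$-marginal of $f^2\omega$ is $\chi^2p$, which is within $\eta^2$ of $p$ in $L^1$. Therefore $\int\mu(F)^2\pi(F)Q_F\,dF$ is within $6\eta$ of $p$ in $L^1$. Normalizing it at most doubles this distance, and total variation is half the $L^1$ distance. ∎

We now show that $k$ factors can imitate any mean shift with Frobenius norm up to order $k\sigma$.

**Proposition 11.** For each $\epsilon>0$ there is $c_\epsilon>0$ with the following property. Let $k\ge0$ be an integer, and let $N$ be an $n\times T$ matrix with $\|N\|_F\le c_\epsilon(k+1)\sigma$. Then the law of $N+\sigma G$ is within total variation $\epsilon$ of a mixture of laws of $L+G\Sigma^{1/2}$, where $\operatorname{rank}L\le k$ and $\frac12\sigma^2I\preceq\Sigma\preceq\sigma^2I$. For $k=0$ one may take $\Sigma=\sigma^2I$.

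*Proof.* For $k=0$, use $\operatorname{TV}(N+\sigma G,\sigma G)\le\|N\|_F/(2\sigma)$.

Let $k\ge1$. It suffices to approximate $N+G$, when $\|N\|_F/k$ is small, by a mixture of laws of $L+G\Pi$, with $\operatorname{rank}L\le k$ and $\Pi$ an orthogonal projection. Adding an independent copy of $G$ and multiplying by $\sigma/\sqrt2$ then gives the proposition. Put $\eta=\min(\epsilon/6,1/12)$.

*Step 1: nodes.* Let $e_k(w)=\sum_{i\le k}w^i/i!$. For $|w|\le k/4$,
$$|e^w-e_k(w)|\le4^{-k}e^k<e^{-k/4}\le|e^w|,$$
so $e_k(w)\ne0$. Hence $e_k(-kz/4)=\prod_{j=1}^k(1-\theta_jz)$ with $|\theta_j|<1$. Its logarithm is $-kz/4+O(z^{k+1})$. The power sums $\tau_i=\sum_j\theta_j^i$ therefore satisfy
$$\tau_1=k/4,\qquad \tau_i=0\quad(2\le i\le k),\qquad |\tau_i|\le k.$$
The $\theta_j$ are the roots of a real monic polynomial. Let $\Theta$ be its companion matrix.

*Step 2: the mixture.* Put $A=4N/k$ and $Z=Y-N$. For $F\in\mathbb R^{T\times k}$, let
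$$\omega(Y,F)=\varphi(Y)\,\varphi(F-A^\top ZF\Theta).$$
For fixed $F$, this is proportional to a Gaussian density $Q_F$ with covariance $\preceq I$.

Let $\Pi$ project onto the orthogonal complement of the columns of $F$. The second factor depends on $Y$ only through $Y(I-\Pi)$. So under $Q_F$, the matrix $Y\Pi$ has the law of $G\Pi$ and is independent of $L=Y(I-\Pi)$, which has rank at most $k$. Each $Q_F$ is thus a mixture of the required form.

The linear map $F\mapsto F-A^\top ZF\Theta$ has determinant $\prod_j\det(I-\theta_jA^\top Z)$. With $p(Y)=\varphi(Y-N)$, wherever this determinant is nonzero we get
$$\ell(Y)=\frac{\varphi(Y-N)}{\varphi(Y)}\prod_j|\det(I-\theta_jA^\top Z)|.$$

*Step 3: the good set.* Put $B_Z(w)=(I-wA^\top Z)^{-1}A^\top$. Let $\mathcal G$ be the set of $Y$ such that $B_Z(w)$ exists and $\|B_Z(w)\|_F\le\eta/4$ for all complex $|w|\le2$. Differentiating the determinant gives, with $g_i$ as in (1),
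$$B_Z(w)^\top=\frac{\sum_{i\ge1}(-w)^{i-1}\nabla g_i(Z)}{1+\sum_{i\ge1}(-w)^ig_i(Z)}.$$
Under $p$, the matrix $Z$ is standard Gaussian. Since $g_i$ is multilinear and homogeneous of degree $i$, we have $\mathbb E\|\nabla g_i\|_F^2=i\,\mathbb Eg_i^2$. If $\|A\|_F\le1/4$, then (1) gives
$$\mathbb E\sum_{i\ge1}2^i|g_i|\le4\|A\|_F,\qquad \mathbb E\sum_{i\ge1}2^{i-1}\|\nabla g_i\|_F\le4\|A\|_F.$$
We have $Y\in\mathcal G$ whenever these two sums are at most $1/2$ and $\eta/8$, respectively. So $p(\mathcal G^c)\le40\|A\|_F/\eta\le\eta^2$, provided $\|A\|_F\le\eta^3/40$.

*Step 4: the gradient.* If $Y\in\mathcal G$ and $\|H\|_F<1/\eta$, then
$$B_{Z+H}(w)=(I-wB_Z(w)H)^{-1}B_Z(w)$$
exists and has Frobenius norm at most $\eta/2$ for $|w|\le2$. By Cauchy's estimate, $\|(A^\top Z)^iA^\top\|_F\le2^{-i}\eta/2$ throughout the $(1/\eta)$-neighborhood of $\mathcal G$. There,
$$\nabla\log\ell=N-\sum_j\theta_jB_Z(\theta_j)^\top=N-\sum_{i\ge0}\tau_{i+1}\big((A^\top Z)^iA^\top\big)^\top.$$
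The term $i=0$ cancels $N$, and the terms $1\le i<k$ vanish. Thus $\|\nabla\log\ell\|_F\le k2^{-k}\eta\le\eta$. Apply Lemma 10. ∎

**Proof of Theorem 2.** Put $\epsilon=(1-2\alpha)/2$. If mixtures of laws with coefficients $0$ and $\delta$ are within total variation $\epsilon$, the minimax error is at least $\delta/2$. Otherwise an estimator would give a test with both error probabilities at most $\alpha$.

Write $X=X_{\le j}+X_{>j}$ for the singular value decomposition split after $j$ terms.

(a) Split $X_{\le j}=X'+X''$, with ranks at most $\min(j,r)$ and $(j-r)_+$. Put $k=r-(j-r)_+$ and $\delta=c_\epsilon(k+1)\sigma/d_j$. If $d_j=0$, take $\delta$ arbitrarily large. With coefficient $\delta$, fixed effects $-\delta X'$ and white noise, the observation is
$$\delta X''+(\delta X_{>j}+\sigma G).$$
By Proposition 11, its law is within $\epsilon$ of a mixture of laws with coefficient $0$ and fixed effects $\delta X''+L$ of rank at most $r$. Finally, $k+1\ge(2r+1-j)/2$. For $j=2r$ we have $k=0$, so only white noise is used.

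(b) Put $k=r-r_*-j$ and define $\delta$ by the same formula. Then
$$\beta X+M+\sigma G=(\beta-\delta)X+(M+\delta X_{\le j})+(\delta X_{>j}+\sigma G).$$
By Proposition 11, this law is within $\epsilon$ of a mixture of laws in the submodel with coefficient $\beta-\delta$. So the interval contains both $\beta$ and $\beta-\delta$ with probability at least $1-2\alpha-\epsilon=\epsilon$. Its expected length is at least $\epsilon\delta$. ∎

## 5. White noise: proof of Theorem 3

We have $\sqrt{m/2-2r}\,s_{\lceil m/2\rceil}\le d_{2r}\le\sqrt m\,s_{r+1}$. So Theorems 1 and 2 cover $r$ below any constant depending on $\alpha$, and also the case $s_{r+1}=0$. Assume from now on that $r$ is large and $s_{r+1}>0$.

### 5.1 Upper bound

Put $k=\lceil m/2\rceil\ge50r$ and assume $s_k>0$. Let $U,V$ contain the leading $k$ singular vectors. Form $(s_k/\sigma)\operatorname{diag}(s_1,\dots,s_k)^{-1}U^\top YV$, and add independent Gaussian noise to bring every variance up to $1$. Then add and subtract a further independent $G$, and divide by $\sqrt2$. We obtain two independent observations
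$$Y_i=uI_k+L+G_i,\qquad u=\frac{\beta s_k}{\sqrt2\,\sigma},\qquad \operatorname{rank}L\le r.$$

Choose $(u_1,L_1)$ measurably, with $\operatorname{rank}L_1\le r$, so that $\|Y_1-u_1I-L_1\|$ is within $1$ of its infimum. By (DS), $\|G_1\|\le3\sqrt k$ except with probability $e^{-k/2}$. Condition on such a $Y_1$. Then
$$N=\frac{\operatorname{sym}((u-u_1)I+L-L_1)}{7\sqrt k}$$
has norm at most $1$. It has the eigenvalue $x=(u-u_1)/(7\sqrt k)$ with multiplicity at least $k-4r$. From $Y_2$ we observe $W=N+H$, where $H=\operatorname{sym}G_2/(7\sqrt k)$.

Let $H'$ be an independent copy of $H$. For a real polynomial $g$, put
$$\hat\mu(g)=\mathbb E_{H'}\operatorname{tr}g(W+\mathrm iH').$$
This is real by the symmetry of $H'$. The law of $H+\mathrm iH'$ is invariant under multiplication by complex units, so $\mathbb E\hat\mu(g)=\operatorname{tr}g(N)$. For $g(y)=y^j$ with $1\le j\le k$, (P), Jensen's inequality and (DS) give
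$$\operatorname{Var}\hat\mu(g)\le j^2\,\mathbb E(1+\|H\|+\|H'\|)^{2j-2}\le C^j.$$

Let $\mathcal P$ be the set of real polynomials of degree at most $J$ that are bounded by $1$ on $[-1,1]$. Expansion in Chebyshev polynomials shows that their coefficients are bounded by $C^J$. For $J=\lfloor c\log r\rfloor$, with $c$ a small absolute constant, it follows that
$$\mathbb E\sup_{g\in\mathcal P}|\hat\mu(g)-\operatorname{tr}g(N)|\le\sqrt r.$$
Also $|\operatorname{tr}g(N)-kg(x)|\le8r$ for $g\in\mathcal P$. Let $\hat x\in[-1,1]$ minimize $\sup_{g\in\mathcal P}|\hat\mu(g)-kg(\hat x)|$. Except with probability $r^{-1/2}$,
$$\sup_{g\in\mathcal P}|g(\hat x)-g(x)|\le18r/k<1/2.\tag{5}$$

Put $\vartheta=\arcsin(|\hat x-x|/2)$. Let $j\le J$ be the largest odd integer with $j\vartheta\le\pi/2$. Apply (5) to $g(y)=\mathsf T_j((y-x)/2)$, where $\mathsf T_j$ is the Chebyshev polynomial. This gives $\sin(j\vartheta)\le18r/k<1/2$.

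Therefore $(j+2)\vartheta\le3j\vartheta<\pi/2$, and maximality forces $j+2>J$. Hence $|\hat x-x|\le2\vartheta\le Cr/(kJ)$. The estimator $u_1+7\sqrt k\,\hat x$ of $u$ has error at most $Cr/(\sqrt k\log r)$, except with probability $e^{-k/2}+r^{-1/2}\le\alpha$. This proves the upper bound.

### 5.2 Lower bound

Now put $k=\lfloor r/2\rfloor$ and $\eta=(1-2\alpha)/24$.

*Step 1: reduction.* We will construct mixtures of the $m\times m$ laws $L_0+G$ and $\delta I+L_1+G$, with $\operatorname{rank}L_i\le k$. They will be within total variation $12\eta$, with $\delta\gtrsim k/(\sqrt m\log k)$.

This suffices. Write $X_{>r}=s_{r+1}P_1P_2$, where $P_1$ is $n\times m$, $P_2$ is $m\times T$, and both are contractions. Split $X_{\le r}=X'+X''$ into parts of rank at most $r-k$. Put $b=\sigma\delta/s_{r+1}$. Apply $Y\mapsto\sigma P_1YP_2+bX'$ to both mixtures, and add independent Gaussian noise to make the error white with variance $\sigma^2$. The resulting mixtures have coefficients $0$ and $b$. Their fixed effects, $bX'+\sigma P_1L_0P_2$ and $-bX''+\sigma P_1L_1P_2$, have rank at most $r$. Total variation has not increased, so $\mathcal R_0\ge b/2$.

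*Step 2: real nodes.* We find $J\asymp\log k$ and $\theta\in[-1,1]^k$ whose power sums satisfy
$$\tau_1\ge k/(8J),\qquad \tau_3=\tau_5=\dots=\tau_{2J-1}=0.\tag{6}$$
For $1\le i\le J$, put $x_i=2i-1$ and $a_i=x_i^{-1}\prod_{j\ne i}x_j^2/(x_j^2-x_i^2)$. Lagrange interpolation at the points $x_i^2$, evaluated at $0$, gives
$$\sum_ia_ix_i=1,\qquad \sum_ia_ix_i^{2s+1}=0\quad(1\le s<J).$$
Using $\prod_{j\ne i}|x_j^2-x_i^2|=4^{J-1}(J-i)!\,(J+i-1)!/x_i$, we get
$$|a_i|=\frac{8J}{16^Jx_i^2}\binom{2J}{J}\binom{2J-1}{J-i}\le\frac4{\pi x_i^2}.$$
So $\sum_i|a_i|<2$.

The $a_i$ have the common denominator $16^J\operatorname{lcm}(1,\dots,2J)^2$. By Chebyshev's bound on the least common multiple, this is at most $e^{CJ}$. Choose $J=\lfloor c\log k\rfloor$ so that it is at most $k/4$, and let $n_1\in[k/4,k/2]$ be a multiple of it. List $\operatorname{sign}(a_i)x_i/(2J)$ exactly $n_1|a_i|$ times, and pad with zeros to length $k$. This proves (6).

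*Step 3: two families of mixtures.* Let $B\ge1$ and $\Gamma\ge2B$ be constants to be chosen. Put
$$\Omega=\{Y:\|Y\|\le B\sqrt m\},\qquad S=\frac{\operatorname{sym}Y}{\Gamma\sqrt m}.$$
For $u\in\mathbb R$ and $F=(f_1,\dots,f_k)\in\mathbb R^{m\times k}$, define
$$\omega_{u,\theta}(Y,F)=\varphi(Y-uI)\exp\Big(-\tfrac12\sum_jf_j^\top(I-\theta_jS)f_j\Big).$$
For fixed $F$, this is proportional to the density of $uI+L+G$, where $L=\sum_j\theta_jf_jf_j^\top/(2\Gamma\sqrt m)$ has rank at most $k$.

On $\Omega$ we have $\|S\|\le1/2$. There the integral over $F$ is proportional to $e^{-V_{u,\theta}}$, where
$$V_{u,\theta}=\tfrac12\|Y-uI\|_F^2+\tfrac12\sum_j\log\det(I-\theta_jS),$$
$$\nabla V_{u,\theta}=Y-uI-\frac1{2\Gamma\sqrt m}\sum_{i\ge1}\tau_iS^{i-1}.$$
Take $\delta=\tau_1/(\Gamma\sqrt m)$. Replacing $\theta$ by $-\theta$ leaves the even power sums unchanged. So (6) gives
$$\|\nabla V_{\delta,-\theta}-\nabla V_{0,\theta}\|_F\le\frac{2k}{\Gamma}\Big(\frac B\Gamma\Big)^{2J}\quad\text{on }\Omega.\tag{7}$$

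*Step 4: a law close to both.* Let $V=V_{0,\theta}$ and $p\propto e^{-V}\mathbf 1_\Omega$. On $\Omega$ we have $\|(I-\theta_jS)^{-1}\|\le2$, so
$$\nabla^2V\succeq\Big(1-\frac{2k}{\Gamma^2m}\Big)I\succeq\tfrac12I,\qquad \|\nabla V-Y\|_F\le k/\Gamma\le m.$$
By (BL) and a union bound over two $\frac14$-nets of the unit sphere, $\mathbb E_p\|Y-\mathbb E_pY\|\le C\sqrt m$.

Since $\Omega$ is convex and contains $0$, the divergence theorem for the field $Ye^{-V}$ gives $\mathbb E_p\langle Y,\nabla V\rangle\le m^2$. Thus $\mathbb E_p\|Y\|_F^2\le m^2+m\,\mathbb E_p\|Y\|_F$, and so $\mathbb E_p\|Y\|_F\le2m$. The law $p$ is invariant under orthogonal conjugation, so $\mathbb E_pY$ is a multiple of $I$. Its operator norm is therefore at most $2\sqrt m$. Altogether, $\mathbb E_p\|Y\|\le C_1\sqrt m$, where $C_1$ does not depend on $B$ or $\Gamma$.

Take $\mathcal G=\{\|Y\|\le C_1\eta^{-2}\sqrt m\}$ and $B=C_1\eta^{-2}+\eta^{-1}$. Then $p(\mathcal G)\ge1-\eta^2$, and the open $(1/\eta)$-neighborhood of $\mathcal G$ lies in $\Omega$. Since $J\asymp\log k$, we can choose $\Gamma$, depending only on $\eta$, so that the right side of (7) is at most $\eta$.

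Lemma 10 now applies to $p$ with $\omega_{0,\theta}$, for which $\ell$ is constant, and with $\omega_{\delta,-\theta}$, by (7). The two resulting mixtures are within $12\eta$ of each other. By (6), $\delta\gtrsim k/(\sqrt m\log k)$. This completes the proof. ∎
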